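\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\h}{{\mathfrak h}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\cL}{{\mathcal L}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\trdeg}{trdeg}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}
\newtheorem*{fact}{Fact}
\newtheorem*{Sconjecture}{Schanuel's Conjecture}
\newtheorem{corollary}{Corollary}
\newtheorem{example}{Example}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
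\begin{document}
\title[Hearing the universal cover]{On locally symmetric spaces,
geodesic lengths and hearing the universal cover}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $M$ be a compact locally symmetric manifold or orbifold of
nonpositive curvature. We show that, among all such spaces, the Laplace
spectrum of $M$ determines its universal cover up to isometry.
The set of lengths of closed geodesics, without multiplicities,
already determines the non-Euclidean part of the cover.
The spaces may be reducible and their factors may be scaled
independently.

When hyperbolic surfaces with transcendental traces occur as factors,
we use Schanuel's conjecture, of which a proof has recently been
announced. In all other cases the argument is independent of it.
\end{abstract}
\maketitle

\section{Introduction}
Let $Y=E\times X$ be the product of a Euclidean space $E$ and a
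symmetric space $X$ of noncompact type, and let $M=\Gamma\backslash Y$
be a compact quotient by a discrete group of isometries.
The spectrum of the Laplacian on functions does not determine $M$,
not even for hyperbolic surfaces (\cite{V}). For general Riemannian
manifolds it does not determine the local geometry either (\cite{Go}).
This leads to the question: Are two isospectral compact locally
symmetric spaces of nonpositive curvature locally isometric?

The answers known to us concern irreducible $Y$.
For absolutely simple groups, Prasad and Rapinchuk (\cite{PR},
\cite{PR2}) showed that the rational multiples of the geodesic lengths
determine the Killing--Cartan type, up to interchanging $B_n$ and $C_n$.
In higher rank they assume Schanuel's conjecture.
Yeung (\cite{Y}) separated these two types by the spectrum.
Linowitz and Meyer (\cite{LM}) deduced from \cite{PR} that the real form
is determined as well, apart from the pair $SO(n+1,n)$, $Sp_{2n}(\R)$,
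and applied this to the problem of hearing orbifold singularities.
Recently Pujahari and Satpathy (\cite{PS}) distinguished the spaces in
seven classical families by heat invariants, leaving out some low
dimensions and three pairs of families.
For reducible $Y$ all heat invariants together are insufficient
(example~\ref{ex-heat}).

We show that the answer is positive: {\em Isospectral compact locally
symmetric orbifolds of nonpositive curvature have isometric universal
covers} (thm.~\ref{thm-spectrum}). Consequently, within this class,
a singular orbifold is never isospectral to a manifold
(cor.~\ref{cor-orbifold}).

The reason is a statement about lengths alone: {\em The set of lengths
of closed geodesics determines $X$, including the scale of each
irreducible factor} (thm.~\ref{thm-length}). Neither a marking nor
multiplicities are needed.

Our proof of these results does not use Schanuel's conjecture if the
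eigenvalues of the two groups, in the adjoint representations attached
to the non-Euclidean factors, are algebraic. This is automatic unless a
Fuchsian group with a transcendental trace occurs as an irreducible
factor. For that remaining case we do use the conjecture, and with it
thm.~\ref{thm-length} extends to all finitely generated Zariski-dense
groups. A proof of Schanuel's conjecture, with a formalization in Lean,
was released by OpenAI in December 2026 (\cite{OAI}).
Since it is so recent, we keep the dependence visible in the statements.

The square of a geodesic length is a quadratic form in the logarithms of
the absolute values of eigenvalues. Hence one has to turn a quadratic
relation into linear ones, and then to recover a root system from these.

We begin by constructing exponentially many elements whose eigenvalues
have the largest possible Galois group and do not admit unexpected roots
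in their splitting field, and of which only boundedly many satisfy any
one multiplicative relation (thm.~\ref{thm-generic}).

Next we pair each of them with an element of the same length in the
second group. The theorems of Pila--Wilkie and Ax, combined in the
manner of Pila and Zannier (\cite{PZ}), show that for at least one pair
the equality of lengths comes from a rational linear isometry
(prop.~\ref{prop-linked}).

A Galois argument, as in the isogeny theorem of \cite{PR}, then
identifies the two Weyl groups. This leaves open a rational scale on each
factor, and the choice between $B_n$ and $C_n$. Both are settled by the
condition on roots, which identifies the weight lattices.

\section{Eigenvalues in Zariski-dense groups}
\subsection{Lengths and eigenvalues}
Either factor of $Y=E\times X$ may be a point.
We have $\Isom(Y)=\Isom(E)\times\Isom(X)$ and write
$\gamma_E,\gamma_X,\Gamma_E,\Gamma_X$ for the projections of an element
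or a subgroup. Put $\ell(\gamma)=\inf_y d(y,\gamma y)$, and let
$L(\Gamma)$ be the set of positive numbers $\ell(\gamma)$,
$\gamma\in\Gamma$, for which the infimum is attained.
For discrete $\Gamma$ these are the lengths of the closed geodesics of
$\Gamma\backslash Y$, primitive or not. If $\Gamma$ is finitely
generated, $|\gamma|$ denotes a word length.

Let $\g$ be the Lie algebra of $\Isom(X)$, and let
$\Ad\gamma\in\Aut(\g_\C)$ be the automorphism induced by $\gamma_X$.
We call $\gamma$ {\em inner} if $\Ad\gamma\in\Int(\g_\C)$, and $\Gamma$
{\em Zariski-dense} if its inner elements have Zariski-dense image in
$\Int(\g_\C)$.

Fix a maximally split Cartan subalgebra $\h\subset\g$ with split part
$\fa$. Let $\Phi$, $W$, $P$ be the root system, Weyl group and weight
lattice of $(\g_\C,\h_\C)$, and let $V=P\otimes\Q$.
The simple ideals $\g^{(j)}$ of $\g_\C$ give a decomposition
$V=\bigoplus V^{(j)}$ into nontrivial, absolutely irreducible, pairwise
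non-isomorphic $W$-modules.
Complex conjugation defines an involution $\sigma$ of $V$ by
$(\sigma\chi)(H)=\overline{\chi(H)}$ for $H\in\h$.
Its fixed space $V^+$ is a rational structure on $\fa^*$, and
rationality in $\fa$ always refers to it.
Since $\g$ has no compact ideal,
\begin{equation}\label{eq-noncompact}
\text{each $V^{(j)}$ contains a root $\alpha$ with
$\alpha+\sigma\alpha\ne0$.}
\end{equation}
The metric of $X$ is given by a positive multiple of the Killing form on
each simple ideal of $\g$. This defines a scalar product on $V\otimes\R$
which is invariant under $W$ and $\sigma$ and which, on $V^+$, is dual to
the scalar product of $\fa$.

If $\gamma_X\in\Isom(X)^0$, its hyperbolic part is conjugate in this
group to $\exp\lambda(\gamma)$ for a unique $\lambda(\gamma)$ in a fixed
closed Weyl chamber of $\fa$. In general put
$\lambda(\gamma)=\lambda(\gamma^m)/m$ for a suitable $m>0$.
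The absolute values of the eigenvalues of $\Ad\gamma$ are $1$ and the
numbers $e^{\alpha(\lambda(\gamma))}$, $\alpha\in\Phi$, and
\begin{equation}\label{eq-length}
\ell(\gamma)^2=\ell(\gamma_E)^2+\|\lambda(\gamma)\|^2 .
\end{equation}
The element $\gamma$ is {\em loxodromic} if $\lambda(\gamma)$ lies in the
open chamber. If $X$ is not a point, loxodromic elements of $\Gamma$
satisfy $\ell(\gamma)\in L(\Gamma)$.

Let $\Omega$ be the quotient of $\C^*$ by the roots of unity.
It is a $\Q$-vector space, and we write $[z]$ for the class of $z$.
Let $U(\gamma)\subset\Omega$ be the span of the eigenvalues of
$\Ad\gamma$. As $\Ad\gamma$ is real, $U(\gamma)$ also contains their
absolute values.

\begin{lemma}\label{lemma-inner}
We have $\dim U(\gamma)\le\dim V$. If equality holds, $\gamma$ is inner.
\end{lemma}
\begin{proof}
Let $s$ be the semisimple part of $\Ad\gamma$. The identity component of
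the Zariski closure of $\langle s\rangle$ is a torus of dimension
$\dim U(\gamma)$ in $\Int(\g_\C)$ which commutes with $s$.
If it is maximal, $s$ fixes a Cartan subalgebra pointwise and is therefore
inner. The unipotent part is always inner.
\end{proof}

Let $G$ be the simply connected Chevalley group over $\Z$ belonging to
$\g_\C$, with split maximal torus $T$ belonging to $\h_\C$.
A {\em lift} of an inner element $\gamma$ is a preimage of $\Ad\gamma$
in $G(\C)$. For $t\in T(\C)$ let
\[
\theta_t:V\to\Omega
\]
be the linear map with $\theta_t(\chi)=[\chi(t)]$ for $\chi\in P$.
If $t$ is conjugate to the semisimple part of a lift of $\gamma$, then
$U(\gamma)=\theta_t(V)$.

\begin{lemma}\label{lemma-normal}
Let $\gamma$ be inner with $\Ad\gamma$ regular semisimple.
Assume that its centralizer $\h'\subset\g$ is a maximally split Cartan
subalgebra, as is the case if $\gamma$ is loxodromic.
Then each lift of $\gamma$ is conjugate to some $t\in T(\C)$ with
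\begin{equation}\label{eq-normal}
\theta_t(\sigma\chi)=\overline{\theta_t(\chi)}\quad(\chi\in V),\qquad
\theta_t(\chi)=[e^{\chi(\lambda(\gamma))}]\quad(\chi\in V^+).
\end{equation}
\end{lemma}
\begin{proof}
Conjugate in $\Isom(X)^0$ so that the hyperbolic part becomes
$\exp\lambda(\gamma)$. Then $\h$ and $\h'$ are Cartan subalgebras of the
centralizer of $\lambda(\gamma)$. (For loxodromic $\gamma$ this
centralizer has $\fa$ in its center, so $\fa\subset\h'$.)
Both being maximally split, they are conjugate by an element fixing
$\lambda(\gamma)$. Thus we may assume $\h'=\h$, so that the lift is an
element $t\in T(\C)$. For every root we now have
$(\sigma\alpha)(t)=\overline{\alpha(t)}$ and
$|\alpha(t)|=e^{\alpha(\lambda(\gamma))}$.
It remains to note that the roots span $V$ and the elements
$\alpha+\sigma\alpha$ span $V^+$.
\end{proof}

\subsection{Statement of theorem~\ref{thm-generic}}
Let $\Gamma$ be finitely generated. A finitely generated field
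$F\subset\C$ is {\em admissible} for $\Gamma$ if it contains the
coefficients of the characteristic polynomials of all $\Ad\gamma$, and
if all lifts of inner elements of $\Gamma$ lie in $G(F)$.
These lifts form a finitely generated group, so every sufficiently large
finitely generated field is admissible.

Let $t\in T(\C)$ be conjugate to the semisimple part of an element of
$G(F)$. Its image in $T/W$ is $F$-rational. Hence $t\in T(\bar F)$, and
each element of $\Gal(\bar F/F)$ maps $t$ to some $wt$, $w\in W$.
It then maps $\theta_t(\chi)$ to $\theta_t(w^{-1}\chi)$.
The field $F(t)$ generated by all $\chi(t)$, $\chi\in P$, is Galois
over $F$ of degree at most $\#W$. If the degree equals $\#W$, every $w$
occurs.

\begin{definition}
Let $N\ge2$. An element of $G(F)$ is {\em $N$-generic} over $F$ if it
is conjugate to a regular element $t\in T(\C)$ such that
\begin{enumerate}
\item $[F(t):F]=\#W$,
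\item if $\chi\in P$ and $\chi(t)=\zeta y^N$ with $y\in F(t)$ and a root
of unity $\zeta$, then $\chi\in NP$.
\end{enumerate}
An element of $\Gamma$ is {\em $N$-generic} if it is inner and has an
$N$-generic lift.
\end{definition}

These conditions do not depend on the choice of $t$.
They imply that $\theta_t$ is injective, since otherwise its kernel would
contain a primitive vector of $P$, contrary to (2).

\begin{theorem}\label{thm-generic}
Assume that $X$ is not a point. Let $\Gamma\subset\Isom(Y)$ be finitely
generated and Zariski-dense, $F$ admissible and $N\ge2$.

Then there are $\delta,C>0$ and, for every large $n$, a set
$B_n\subset\Gamma$ of at least $e^{\delta n}$ loxodromic $N$-generic
elements of word length at most $Cn$ such that
\[
\#\{\gamma\in B_n:\chi(\lambda(\gamma))=c\}\le C
\]
for all $\chi\in V^+\setminus\{0\}$ and $c\in\R$.
\end{theorem}

For Zariski-dense subgroups of $SL_2(\C)$, the existence of infinitely
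many pairwise multiplicatively independent eigenvalues is due to
Winkelmann (\cite{W}, Thm.~1). As there, we separate eigenvalues by
traces of products and control roots and roots of unity over a finitely
generated field. Elements with property (1) are the generic elements of
\cite{PR}. Prop.~\ref{prop-coset} below is an instance of Hilbert
irreducibility for algebraic groups (cf.~\cite{C}, \cite{Z}), for which
we include a direct proof.

\subsection{Reduction modulo primes}
We need a form of strong approximation. For $H\subset GL_d(\F_p)$ let
$H^+$ be the subgroup generated by the elements $u$ of order $p$, and
let $\widetilde H$ be the algebraic group generated by the corresponding
one-parameter groups $s\mapsto\exp(s\log u)$.
Nori's theorem (\cite{N}, Thm.~B) states that $H^+=\widetilde H(\F_p)^+$
once $p$ is large in terms of $d$.

\begin{lemma}\label{lemma-nori}
Let $\Lambda\subset G(F)$ be finitely generated and Zariski-dense.
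There is a finitely generated normal ring $R$ with fraction field $F$
such that $\Lambda\subset G(R)$ and every homomorphism $R\to\F_p$ maps
$\Lambda$ onto $G(\F_p)$.
\end{lemma}
\begin{proof}
Embed $G$ in some $SL_d$ over $\Z$. By Jordan's theorem there is an
integer $k>0$ such that, for all $p$, every subgroup of
$GL_{\dim G}(\F_p)$ of order prime to $p$ satisfies the law
$[x^k,y^k]=1$. By density, $\Ad\Lambda$ spans
$\prod_j\operatorname{End}(\g^{(j)})$, and for each $j$ some commutator
$[x^k,y^k]$ with $x,y\in\Lambda$ acts nontrivially on $\g^{(j)}$.

Take a finitely generated normal ring $R$ with fraction field $F$ and
$\Lambda\subset G(R)$. After inverting one nonzero element, both
properties persist under every homomorphism $R\to\F_p$, and $p$ is as
large as we please. Let $H$ be the image of $\Lambda$.

By the second property, for each $j$ some $u\in H$ of order $p$ acts
nontrivially on $\g^{(j)}$. For large $p$ we have
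$\widetilde H\subset G$: the equations of $G$, evaluated on
$\exp(s\log u)$, are polynomials of bounded degree vanishing for all
$s\in\F_p$. The Lie algebra of $\widetilde H$ is $H$-stable and contains
all $\log u$. Hence it projects nontrivially to each $\g^{(j)}$, and by
the first property it is the whole Lie algebra of $G$.
Thus $\widetilde H=G$. Since $G$ is simply connected, $G(\F_p)$ is
generated by elements of order $p$, and Nori's theorem gives $H=G(\F_p)$.
\end{proof}

For every $m$ there are homomorphisms $R\to\F_p$ with arbitrarily large
$p\equiv1\bmod m$. To see this, specialize $R$ into a number field
containing the $m$-th roots of unity and use completely split primes.

\subsection{A coset of generic elements}
The algebraic closure of $\Q$ in $F$ is a number field. Hence we may fix
an integer $m_0$ which is divisible by the order of every root of unity of
degree at most $(\#W)^2$ over $F$.

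\begin{proposition}\label{prop-coset}
Let $\Lambda\subset G(F)$ be finitely generated and Zariski-dense.
Then some coset of a normal subgroup of finite index in $\Lambda$
consists of $N$-generic elements.
\end{proposition}
\begin{proof}
Let $R$ be as in lemma~\ref{lemma-nori}. We choose finitely many
homomorphisms $R\to\F_p$, each with an element $g_p\in G(\F_p)$.
\begin{enumerate}
\item[(i)] For each $w\in W$ we take one for which $g_p$ is conjugate over
$\bar\F_p$ to a regular $s\in T(\bar\F_p)$ whose Frobenius image is $ws$.
This is possible for large $p$, because the maximal $\F_p$-torus of type
$w$ then has regular rational points.
\item[(ii)] For each nonzero class $\chi\in P/NP$ we take one with
$p\equiv1\bmod Nm_0$, and a regular $g_p\in T(\F_p)$ such that
$\chi(g_p)$ is not an $N$-th power in $\F_p$.
The points at which $\chi$ is an $N$-th power form a proper subgroup of
$T(\F_p)$, and the proportion of non-regular points is $O(1/p)$.
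So this is also possible for large $p$.
\end{enumerate}
We choose the primes successively, each larger than the product of the
orders of the preceding groups $G(\F_p)$. As $G(\F_p)$ has no nontrivial
quotient of order less than $p$, the map $\Lambda\to\prod_pG(\F_p)$ is
onto. Let $g$ be in the preimage of $(g_p)_p$. We show that $g$ is
$N$-generic.

The function $D=\prod_{\alpha\in\Phi}(\alpha-1)$ on $T/W$ is nonzero at
each $g_p$. Hence $g$ is conjugate to a regular $t\in T(\C)$, and all our
homomorphisms extend to $R'=R[1/D(g)]$.
Since $G$ is simply connected, $W$ acts freely on the regular part of $T$
in every characteristic. Pulling back $T\to T/W$ along the image of $g$
therefore gives a finite \'etale $W$-torsor $\Spec B\to\Spec R'$.
By (i), the stabilizer of a connected component contains a conjugate of
every $w\in W$, namely a Frobenius element.
A subgroup of a finite group which meets every conjugacy class is the
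whole group. Hence $B$ is a normal domain with fraction field $F(t)$,
and $[F(t):F]=\#W$.

Now let $\chi(t)=\zeta y^N$ as in the definition, and suppose
$\chi\notin NP$. Both $\zeta$ and $y$ lie in $B$, by normality.
The point $g_p$ chosen in (ii) defines a homomorphism $B\to\F_p$ which
takes $t$ to $g_p$. Since $\zeta^{m_0}=1$ and $p\equiv1\bmod Nm_0$, the
image of $\zeta$ is an $N$-th power. Then $\chi(g_p)$ is an $N$-th
power, a contradiction.
\end{proof}

\subsection{Proof of theorem~\ref{thm-generic}}
\begin{proof}
By Benoist (\cite{B}, \S4.3), $\Gamma_X\cap\Isom(X)^0$ contains a
Zariski-dense free group $\Lambda$ of finite rank all of whose nontrivial
elements are loxodromic. Lifting free generators, we regard $\Lambda$ as
a subgroup of $\Gamma$ and also of $G(F)$.
Let $g_0\Lambda_0$ be the coset from prop.~\ref{prop-coset}.
Its elements are regular, hence nontrivial, hence loxodromic.

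Let $\Tr_j$ be the trace on $\g^{(j)}$. For $b\ne b'$ in $\Lambda_0$
the element $b^{-1}b'$ is loxodromic, so by (\ref{eq-noncompact}) it acts
nontrivially on each $\g^{(j)}$. By Burnside's theorem the function
\[
f_{b,b'}(g)=\prod_j\bigl(\Tr_j(gb)-\Tr_j(gb')\bigr)
\]
is not identically zero on $G$. All these functions lie in one
finite-dimensional space, and $g_0\Lambda_0$ is Zariski-dense.
Hence there is a finite set $S\subset g_0\Lambda_0$ on which no
$f_{b,b'}$ vanishes identically.

Consider the $2^n$ positive words of length $n$ in two free generators of
$\Lambda_0$. Let $k$ be the number of functions $b\mapsto\Tr_j(gb)$ with
$g\in S$. A function on a set of $m$ elements is constant or injective on
some subset with at least $\sqrt m$ elements. Thus there is a set $A_n$ of
at least $2^{n/2^k}$ of our words on which each of the $k$ functions is
constant or injective. Pick $b\ne b'$ in $A_n$ and $g\in S$ with
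$f_{b,b'}(g)\ne0$. Then every $\Tr_j$ is injective on $B_n=gA_n$.

It remains to bound the number of $\gamma\in B_n$ with
$\chi(\lambda(\gamma))=c$. For each of them choose $t$ as in
lemma~\ref{lemma-normal}. Then $\theta_t(\chi)=[e^c]$, and $\theta_t$
maps $W\chi$ bijectively onto the Galois orbit of $[e^c]$.
So there are at most $(\#W)!$ possibilities for the restriction of
$\theta_t$ to the span of $W\chi$. This span contains some $V^{(j)}$.
If $t,t'$ give the same restriction, then for every root
$\alpha\in V^{(j)}$ the quotient $\alpha(t)/\alpha(t')$ is a root of unity
of degree at most $(\#W)^2$ over $F$, hence of order dividing $m_0$.
Therefore $\Tr_j$ takes at most $(\#W)!\,m_0^{\#\Phi}$ values on the
elements in question. It is injective on them, so we are done.
\end{proof}

\section{Geodesics of equal length}
\subsection{Linked pairs}
We now consider two groups $\Gamma_i\subset\Isom(E_i\times X_i)$ and mark
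the objects attached to them by the index $i=1,2$.
On $\fa_1\oplus\fa_2$ we have the quadratic form
\[
q(u_1,u_2)=\|u_1\|^2-\|u_2\|^2 .
\]
Its coefficients may be transcendental. An affine subspace is called
{\em rational} if its direction is defined over $\Q$; the base point is
arbitrary.

\begin{definition}
We say that $\gamma_1\in\Gamma_1$ is {\em linked to} $\gamma_2\in\Gamma_2$
if $(\lambda(\gamma_1),\lambda(\gamma_2))$ lies in a rational affine
subspace which projects onto $\fa_1$ and on which $q$ is constant.
\end{definition}

\begin{lemma}\label{lemma-linked}
If $\gamma_1$ is linked to $\gamma_2$, then $\dim\fa_1\le\dim\fa_2$.
In case of equality there is a rational linear isometry
$\psi:\fa_1\to\fa_2$ with $\psi(\lambda(\gamma_1))=\lambda(\gamma_2)$.
\end{lemma}
\begin{proof}
Every $(u_1,u_2)$ in the direction of the subspace satisfies
\[
\|u_1\|=\|u_2\|,\qquad
\langle\lambda(\gamma_1),u_1\rangle=\langle\lambda(\gamma_2),u_2\rangle .
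\]
By the first equation the direction is the graph of a rational isometric
embedding $\psi$. By the second,
$\psi(\lambda(\gamma_1))-\lambda(\gamma_2)$ is orthogonal to the image of
$\psi$.
\end{proof}

We say that $\Gamma$ {\em has algebraic eigenvalues} if all eigenvalues of
all $\Ad\gamma$, $\gamma\in\Gamma$, are algebraic numbers.
We work under either of two hypotheses:
\begin{enumerate}
\item[(A)] $\Gamma_1$ and $\Gamma_2$ are discrete and cocompact and have
algebraic eigenvalues.
\item[(S)] $\Gamma_1$ and $\Gamma_2$ are finitely generated and
Zariski-dense, and Schanuel's conjecture holds.
\end{enumerate}

\begin{proposition}\label{prop-linked}
Assume {\rm(A)} or {\rm(S)}. Suppose that $X_1$ is not a point and
$L(\Gamma_1)\subset L(\Gamma_2)$.

Then there is a field $F$, admissible for both groups, such that for every
$N\ge2$ some loxodromic element of $\Gamma_1$ which is $N$-generic over
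$F$ is linked to an element of $\Gamma_2$.
\end{proposition}

\subsection{Cocompact groups}
The following facts are standard. For the first see also \cite{E}.

\begin{lemma}\label{lemma-cocompact}
Let $\Gamma\subset\Isom(Y)$ be discrete and cocompact.
\begin{enumerate}
\item $\Gamma$ is finitely generated and Zariski-dense, $\Gamma_X$ is
discrete and cocompact, and $\Gamma_E$ is virtually abelian.
\item Every $\gamma\in\Gamma$ has a conjugate in $\Gamma$ of word length
$O(1+\ell(\gamma))$.
\item If $\Gamma$ has algebraic eigenvalues, the absolute values of the
eigenvalues of $\Ad\gamma$ have bounded degree over $\Q$ and logarithmic
height $O(1+|\gamma|)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Finite generation and (2) follow from the \v Svarc--Milnor lemma, after
moving a point of almost minimal displacement into a fixed compact set.

For the rest of (1) we may assume $\Gamma\subset\Isom(Y)^0$.
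The closure of $\Gamma_X$ has finite covolume, so it is Zariski-dense by
Borel's theorem. By Auslander's theorem (\cite{R}, Thm.~8.24), the closure
of the image of $\Gamma$ modulo the translations of $E$ has solvable Lie
algebra. The rotation group being compact, the same holds for the closure
of $\Gamma_X$. By density the Lie algebra of the latter is an ideal of
$\g$, hence zero. Thus $\Gamma_X$ is discrete, and $\Gamma\cap\Isom(E)$
is cocompact in $\Isom(E)$. Its translations form a lattice by
Bieberbach's theorem. The linear parts of $\Gamma_E$ preserve this lattice
and therefore form a finite group.

For (3), the matrix entries of $\Ad\Gamma$ generate a finitely generated
$\bar\Q$-algebra. A $\bar\Q$-homomorphism from it to $\bar\Q$ yields a
representation of $\Gamma$ over a number field with the same
characteristic polynomials. Submultiplicativity of matrix norms at each
place gives the bounds for the eigenvalues $z$, and $|z|^2=z\bar z$ gives
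them for the absolute values.
\end{proof}

\begin{remark}
Up to finite index, $\Gamma_X$ is a product of irreducible lattices.
By Weil's local rigidity, those which are not Fuchsian have algebraic
eigenvalues (\cite{R}, Thm.~7.67). So a discrete cocompact group has
algebraic eigenvalues unless one of these factors is a Fuchsian group with
a transcendental trace.
\end{remark}

\subsection{The case of algebraic eigenvalues}
We use two known results. Definability refers to the o-minimal structure
$\R_{\rm an,exp}$, which has analytic cell decomposition (\cite{DM}).
The first is Pila's refinement of the counting theorem of \cite{PW}.

\begin{fact}[\cite{P}, Thm.~3.6]
Let $(Z_c)$ be a definable family of subsets of $\R^r$, $k\ge1$ and
$\epsilon>0$. There are finitely many definable families of {\em blocks}
such that, uniformly in $c$ and $H\ge1$, the points of $Z_c$ whose
coordinates have degree at most $k$ and height at most $H$ lie in
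$O(H^\epsilon)$ of these blocks, each contained in $Z_c$.
\end{fact}

All we need to know about a block is that it is a connected definable
$C^1$-manifold contained in a semialgebraic set of the same dimension.

\begin{fact}[\cite{Ax}, Thm.~3]
Let $f_1,\ldots,f_d$ be analytic functions on a connected manifold which
are $\Q$-linearly independent modulo constants. Then the transcendence
degree of $f_1,\ldots,f_d,e^{f_1},\ldots,e^{f_d}$ over $\C$ is at least
$d$ plus the generic rank of the Jacobian of $(f_1,\ldots,f_d)$.
\end{fact}

\begin{lemma}\label{lemma-count}
Let $q$ be a real polynomial on $\R^r$, $k\ge1$ and $\epsilon>0$.
The points $u$ with $q(u)=c$ for which $e^{u_1},\ldots,e^{u_r}$ are
algebraic of degree at most $k$ and height at most $H$ lie in
$O(H^\epsilon)$ rational affine subspaces on which $q=c$.
The implied constant does not depend on $c$.
\end{lemma}
\begin{proof}
Apply the first fact to $Z_c=\{x\in\R_{>0}^r:q(\log x)=c\}$.
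By cell decomposition in families, each block is a union of a bounded
number of analytic cells. The cells of top dimension are dense in the
block. So it suffices to show, for such a cell $Q$, that $q=c$ on the
smallest rational affine subspace $A$ containing $\log Q$.

Choose among the $u_j$ a system of coordinates $f_1,\ldots,f_d$ on $A$.
By minimality of $A$ they are, as functions on $Q$, linearly independent
over $\Q$ modulo constants. Their Jacobian has rank $\dim Q$.
The functions $e^{f_j}$ have transcendence degree at most $\dim Q$,
because $Q$ lies in a semialgebraic set of that dimension.
By the second fact $f_1,\ldots,f_d$ are algebraically independent on $Q$.
Hence the polynomial $q-c$ vanishes on $A$.
\end{proof}

\begin{proof}[Proof of proposition~\ref{prop-linked} under {\rm(A)}]
Let $F$ be admissible for both groups, and take $B_n\subset\Gamma_1$ from
thm.~\ref{thm-generic}. For each $\gamma_1\in B_n$ choose
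$\gamma_2\in\Gamma_2$ with $\ell(\gamma_2)=\ell(\gamma_1)=O(n)$.
By lemma~\ref{lemma-cocompact} we may assume $|\gamma_2|=O(n)$.
According to (\ref{eq-length}),
\begin{equation}\label{eq-quadric}
q(\lambda(\gamma_1),\lambda(\gamma_2))
=\ell((\gamma_2)_E)^2-\ell((\gamma_1)_E)^2 .
\end{equation}
Finitely generated virtually abelian groups have polynomial growth.
Hence the right hand side takes only $n^{O(1)}$ values.

Use restrictions of roots as coordinates on $\fa_1\oplus\fa_2$.
Then the exponentials of the coordinates of our points are absolute values
of eigenvalues. They have bounded degree and height $e^{O(n)}$.
By lemma~\ref{lemma-count} with small $\epsilon$, all the points lie in
$O(e^{\delta n/2})$ rational affine subspaces on which $q$ is constant.

If such a subspace does not project onto $\fa_1$, some nonzero
$\chi\in V_1^+$ is constant on it. It then accounts for at most $C$
elements of $B_n$. Since $\#B_n\ge e^{\delta n}$, for large $n$ one of the
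points lies in a subspace which does project onto $\fa_1$.
\end{proof}

\subsection{The general case}
This subsection contains our only use of the following statement, the main
result announced in \cite{OAI}.

\begin{Sconjecture}
For every finite-dimensional $\Q$-subspace $A\subset\C$ one has
$\trdeg_\Q\Q(A,\exp A)\ge\dim_\Q A$.
\end{Sconjecture}

\begin{proof}[Proof of proposition~\ref{prop-linked} under {\rm(S)}]
Let $F_0\subset\R$ be a finitely generated field containing the
coefficients of $q$ in rational coordinates, the matrix entries of
$\Ad\Gamma_i$ in a basis of $\g_i$, and the entries of the affine maps in
$(\Gamma_i)_E$ in orthonormal coordinates.
For $x\mapsto ax+b$ the translation length is the norm of the orthogonal
projection of $b$ to $\ker(a-1)$. So the right hand side of
(\ref{eq-quadric}) always lies in $F_0$.
The coordinates of all $\lambda(\gamma_i)$ lie in the $\Q$-vector space
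\[
\cL=\{x\in\R:e^x\text{ is algebraic over }F_0\}.
\]
For finite-dimensional $A\subset\cL$, Schanuel's conjecture gives
\[
\trdeg_{F_0}F_0(A)-\dim A\ge-\trdeg_\Q F_0 .
\]
Let $\cL_0$ be a subspace for which the left hand side is minimal.
Then elements of $\cL$ which are linearly independent modulo $\cL_0$ are
algebraically independent over $F_0(\cL_0)$.

Let $F\supset F_0$ be admissible for both groups and contain the
exponentials of a basis of $\cL_0$. By thm.~\ref{thm-generic} there is a
loxodromic $N$-generic $\gamma_1\in\Gamma_1$. Choose
$\gamma_2\in\Gamma_2$ of the same length, and write
\[
(\lambda(\gamma_1),\lambda(\gamma_2))=v_0+z_1v_1+\dots+z_dv_d .
\]
Here $v_0$ has coordinates in $\cL_0$, the vectors $v_1,\ldots,v_d$ are
rational, and $z_1,\ldots,z_d\in\cL$ are linearly independent modulo
$\cL_0$. Equation (\ref{eq-quadric}) is a polynomial relation between the
$z_j$ over $F_0(\cL_0)$, hence an identity.
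Thus $q$ is constant on $v_0+\sum\R v_j$.

If this subspace did not project onto $\fa_1$, there would be a nonzero
$\chi\in V_1^+$ with $\chi(\lambda(\gamma_1))\in\cL_0$.
With $t$ as in lemma~\ref{lemma-normal}, $\theta_t(\chi)$ would be fixed
by $\Gal(\bar F/F)$. By genericity $\chi$ would be fixed by $W_1$, which
is impossible.
\end{proof}

\section{Recovering the symmetric space from the lengths}
\begin{theorem}\label{thm-length}
Let $\Gamma_i\subset\Isom(E_i\times X_i)$, $i=1,2$, satisfy {\rm(A)} or
{\rm(S)}, and assume $L(\Gamma_1)=L(\Gamma_2)$.

Then $X_1$ and $X_2$ are isometric.
\end{theorem}
\begin{proof}
Prop.~\ref{prop-linked} and lemma~\ref{lemma-linked}, applied in both
directions, give $\dim\fa_1=\dim\fa_2$. We may assume that this dimension
$r$ is positive.

Consider the $\Q$-linear isometries $\phi$ of $V_1$ onto $V_2$ with
$\phi W_1\phi^{-1}=W_2$. There are at most finitely many, because they
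match the unit normals of the reflecting hyperplanes, and these normals
span. Fix $N\ge2$ such that
\begin{equation}\label{eq-N}
N\phi^{-1}(P_2)\subset P_1,\qquad N\phi(P_1)\subset P_2
\end{equation}
for all of them. Let $F$, $\gamma_1$, $\gamma_2$ be given by
prop.~\ref{prop-linked} for this $N$. Choose $t_1\in T_1(\C)$ conjugate to
an $N$-generic lift of $\gamma_1$ and satisfying (\ref{eq-normal}).
There is also such a pair with the roles of the groups exchanged.
Hence any inequality which we derive between numerical invariants of
$X_1$ and $X_2$ is an equality.

{\em Step 1: $U(\gamma_1)=U(\gamma_2)$.}
Let $\psi$ be the isometry from lemma~\ref{lemma-linked}.
Since it is rational, the absolute values of the eigenvalues of
$\Ad\gamma_1$ and of $\Ad\gamma_2$ span the same subspace of $\Omega$,
namely the $r$-dimensional space $\theta_{t_1}(V_1^+)$.
This subspace lies in $U(\gamma_2)$, which is stable under
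$\Gal(\bar F/F)$. By (\ref{eq-noncompact}), $V_1^+$ projects nontrivially
to each $V_1^{(j)}$ and so generates the $W_1$-module $V_1$.
Therefore $U(\gamma_1)\subset U(\gamma_2)$, and
\[
\dim V_1=\dim U(\gamma_1)\le\dim U(\gamma_2)\le\dim V_2 .
\]
By symmetry equality holds throughout. We write $U$ for the common space.

By lemma~\ref{lemma-inner}, $\gamma_2$ is inner. Let $t_2\in T_2(\C)$ be
conjugate to the semisimple part of a lift. Then $\theta_{t_2}$ is
injective, so $t_2$ is regular and $\Ad\gamma_2$ is regular semisimple.
The absolute values of its eigenvalues span a space of dimension $r$.
So the split part of its centralizer in $\g_2$ has dimension at least $r$,
and this Cartan subalgebra is maximally split.
By lemma~\ref{lemma-normal} we may assume that $t_2$ satisfies
(\ref{eq-normal}) as well. Define
\[
\phi=\theta_{t_2}^{-1}\theta_{t_1}:V_1\to V_2 .
\]
By (\ref{eq-normal}) we have $\phi\sigma_1=\sigma_2\phi$, and
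$\phi^{-1}(\chi)=\chi\circ\psi$ for $\chi\in V_2^+$.
In particular $\phi$ is isometric on $V_1^+$.

{\em Step 2: $F(t_1)=F(t_2)$ and $\phi W_1\phi^{-1}=W_2$.}
An element of $\Gal(\bar F/F)$ which fixes $t_2$ acts trivially on $U$.
As $\theta_{t_1}$ is injective and $W_1$ acts faithfully on $V_1$, it
fixes $t_1$. Thus $F(t_1)\subset F(t_2)$ and
\[
\#W_1=[F(t_1):F]\le[F(t_2):F]\le\#W_2 .
\]
Again equality holds by symmetry. Hence the fields coincide, and the image
of the Galois group in $GL(U)$ is $\theta_{t_i}W_i\theta_{t_i}^{-1}$ for
both values of $i$.

{\em Step 3: $\phi$ is an isometry.}
The pull-back of the scalar product of $V_2$ is invariant under $W_1$.
So the $V_1^{(j)}$ are orthogonal for it, and on $V_1^{(j)}$ it is $s_j$
times the given scalar product, for some $s_j>0$.
It is also invariant under $\sigma_1$. Hence the factor is $s_j$ on all of
$V_1^{(j)}+\sigma_1V_1^{(j)}$. By (\ref{eq-noncompact}) this space
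contains a nonzero vector of $V_1^+$, whence $s_j=1$.

{\em Step 4: $\phi(P_1)=P_2$.}
We now know that (\ref{eq-N}) applies to $\phi$. Let $\chi\in P_2$ and
$\eta=N\phi^{-1}(\chi)\in P_1$. By the definition of $\phi$,
\[
\eta(t_1)=\zeta\,\chi(t_2)^N
\]
for a root of unity $\zeta$, and $\chi(t_2)\in F(t_1)$ by step 2.
Genericity gives $\eta\in NP_1$. Thus $P_2\subset\phi(P_1)$, and the
covolume of $P_2$ is at least that of $P_1$.
By symmetry the covolumes are equal, and so $P_2=\phi(P_1)$.

{\em Step 5: Conclusion.}
The dual of $P_i$ is the coroot lattice. The coroots are precisely the
primitive vectors of this lattice which are negated by a reflection in
$W_i$. Hence $\phi$ matches the coroots, and therefore the roots.
So $\phi$ is an isometric isomorphism
$(\Phi_1,\sigma_1)\to(\Phi_2,\sigma_2)$.

The simple ideals of $\g_i$ correspond to the $\sigma_i$-orbits of
irreducible components of $\Phi_i$. A real simple Lie algebra is
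determined by the root system with involution attached to a maximally
split Cartan subalgebra (\cite{Ar}). Thus $\phi$ pairs the simple ideals
of $\g_1$ with isomorphic simple ideals of $\g_2$.
On each ideal, the multiple of the Killing form which defines the metric
can be read off from the length of a longest root. These multiples
therefore agree too, and $X_1$ is isometric to $X_2$.
\end{proof}

\begin{remark}
The Euclidean factor cannot be recovered in this way. By the four squares
theorem $\R^4/\Z^4$ and $\R^5/\Z^5$ have the same set of lengths.
Nor may $L(\Gamma)$ be replaced by $\Q\cdot L(\Gamma)$, which does not
change when all distances are doubled.
\end{remark}

\section{Laplace spectra of locally symmetric spaces}
Let $\Gamma\subset\Isom(Y)$ be discrete and cocompact, possibly with
torsion. Let $\nu_0\le\nu_1\le\cdots$ be the spectrum of
$M=\Gamma\backslash Y$, i.e.\ the eigenvalues of the Laplacian $\Delta$ on
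$\Gamma$-invariant functions.
For manifolds it is known that the spectrum determines $L(\Gamma)$
(\cite{DKV}; \cite{PR}, Thm.~10.1). The orbifold case was left open in
\cite{LM}, so we give an argument which covers both.

Choose a nonnegative $\beta\in C_c^\infty(Y)$ with
$\sum_\gamma\beta(\gamma y)=1$. Let $p_\tau$ be the heat kernel of $Y$
and put
\[
I_\gamma(\tau)=\int_Y\beta(y)\,p_\tau(y,\gamma y)\,dy>0 .
\]
Then $\sum_ke^{-\tau\nu_k}=\sum_\gamma I_\gamma(\tau)$.
Suppose that the displacement function $d_\gamma(y)=d(y,\gamma y)$ attains
its minimum at a point $y_0$ with $\beta(y_0)>0$.
Whenever the minimum is attained, this can be arranged by conjugating in
$\Gamma$. For small $\tau$ we have
$p_\tau(y,y')\ge c\,e^{-d(y,y')^2/4\tau}$ on compact sets, and
$d_\gamma\le\ell(\gamma)+2\tau$ on the ball of radius $\tau$ around $y_0$.
Hence, for some $c'>0$ and all small $\tau$,
\begin{equation}\label{eq-lower}
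I_\gamma(\tau)\ge c'\,\tau^{\dim Y}e^{-\ell(\gamma)^2/4\tau}.
\end{equation}

\begin{proposition}\label{prop-wave}
The singular support of $\sum_k\cos(s\sqrt{\nu_k})$ in $s>0$ is
$L(\Gamma)$.
\end{proposition}
\begin{proof}
Let $K(s,y,y')$ be the kernel of $\cos(s\sqrt\Delta)$ on $Y$.
The distribution in question is the sum of the even tempered distributions
\[
u_\gamma(s)=\int_Y\beta(y)K(s,y,\gamma y)\,dy .
\]
By finite propagation speed the sum is locally finite, and $u_\gamma$
vanishes for $|s|<\ell(\gamma)$.
Since $Y$ is a Hadamard manifold, $K$ is conormal to $\{s=d(y,y')\}$ for
$s>0$. Thus $u_\gamma$ is smooth at $s>0$ unless $s$ is a critical value
of $d_\gamma$. By convexity such a value is the minimum of $d_\gamma$.
So the singular support in $s>0$ is contained in $L(\Gamma)$.

Conversely, let $l\in L(\Gamma)$. Let $S$ be the finite set of $\gamma$
with $\ell(\gamma)=l$ for which $d_\gamma\le l+1$ somewhere on the support
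of $\beta$. Near $l$, the whole sum differs from
$u=\sum_{\gamma\in S}u_\gamma$ by a smooth function.
Suppose that $u$ is smooth near $l$. As it vanishes on $(-l,l)$, it is the
sum of a compactly supported smooth function vanishing on $[-l,l]$ and a
tempered distribution supported in $|s|\ge l+\epsilon$, for some
$\epsilon>0$. Consequently, for every $m$,
\[
\sum_{\gamma\in S}I_\gamma(\tau)
=(4\pi\tau)^{-1/2}\bigl\langle u,e^{-s^2/4\tau}\bigr\rangle
=O\bigl(\tau^me^{-l^2/4\tau}\bigr)\qquad(\tau\to0).
\]
But all terms on the left are positive, and one of them satisfies
(\ref{eq-lower}). This is a contradiction.
\end{proof}

\begin{theorem}\label{thm-spectrum}
Let $M_i=\Gamma_i\backslash Y_i$, $i=1,2$, be compact connected locally
symmetric orbifolds of nonpositive curvature whose Laplace spectra agree
up to finitely many eigenvalues. Assume that both groups have algebraic
eigenvalues, or else use Schanuel's conjecture {\rm(\cite{OAI})}.

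Then the universal covers $Y_1$ and $Y_2$ are isometric.
\end{theorem}
\begin{proof}
The two distributions of prop.~\ref{prop-wave} differ by a smooth
function, so $L(\Gamma_1)=L(\Gamma_2)$.
By lemma~\ref{lemma-cocompact}, (A) or (S) holds.
Hence $X_1$ and $X_2$ are isometric by thm.~\ref{thm-length}.
Weyl's law gives $\dim Y_1=\dim Y_2$, and so $\dim E_1=\dim E_2$.
\end{proof}

The next consequence was proved in \cite{LM} for absolutely simple groups
other than the pair $SO(n+1,n)$, $Sp_{2n}(\R)$, assuming
length-commensurability and, in higher rank, Schanuel's conjecture.
The passage from a common cover to the conclusion is due to Gordon and
Rossetti (\cite{GR}, Prop.~3.4).

\begin{corollary}\label{cor-orbifold}
In the situation of thm.~\ref{thm-spectrum}, assume that the spectra are
equal and that $M_1$ is a manifold.

Then $M_2$ has no singular points.
\end{corollary}
\begin{proof}
The covers are isometric, and the volumes are equal by Weyl's law.
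So the identity elements contribute equally to the two heat traces, and
the sums $\sum_{\gamma\ne1}I_\gamma(\tau)$ agree.
For $M_1$ this sum is $O(e^{-c/\tau})$ with $c>0$, by the Gaussian upper
bound for $p_\tau$ and the positivity of the injectivity radius.
By (\ref{eq-lower}), a nontrivial element of $\Gamma_2$ with a fixed point
would make it at least $c'\tau^{\dim Y_2}$.
\end{proof}

Finally we show that thm.~\ref{thm-spectrum} cannot be obtained from the
heat invariants.

\begin{example}\label{ex-heat}
On the product of two hyperbolic $3$-spaces of curvatures $-a$ and $-b$
one has $p_\tau(y,y)=(4\pi\tau)^{-3}e^{-(a+b)\tau}$.
Take a closed hyperbolic $3$-manifold $M_0$ with positive first Betti
number, and give $M_0\times M_0$ the metrics with $(a,b)=(1,49)$ and
$(a,b)=(25,25)$. Cyclic covers of degrees $7^3$ and $25^3$ respectively
have the same volume. Hence all their heat invariants agree, although
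they are not locally isometric.
\end{example}

\begin{thebibliography}{DKV}
\bibitem[Ar]{Ar} S.~Araki, On root systems and an infinitesimal
classification of irreducible symmetric spaces,
J. Math. Osaka City Univ. 13 (1962), 1--34.
\bibitem[Ax]{Ax} J.~Ax, On Schanuel's conjectures,
Ann. of Math. 93 (1971), 252--268.
\bibitem[B]{B} Y.~Benoist, Propri\'et\'es asymptotiques des groupes
lin\'eaires, Geom. Funct. Anal. 7 (1997), 1--47.
\bibitem[C]{C} P.~Corvaja, Rational fixed points for linear group actions,
Ann. Sc. Norm. Super. Pisa Cl. Sci. 6 (2007), 561--597.
\bibitem[DM]{DM} L.~van den Dries, C.~Miller, On the real exponential field
with restricted analytic functions, Israel J. Math. 85 (1994), 19--56.
\bibitem[DKV]{DKV} J.~J.~Duistermaat, J.~A.~C.~Kolk, V.~S.~Varadarajan,
Spectra of compact locally symmetric manifolds of negative curvature,
Invent. Math. 52 (1979), 27--93.
\bibitem[E]{E} P.~Eberlein, Euclidean de Rham factor of a lattice of
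nonpositive curvature, J. Differential Geom. 18 (1983), 209--220.
\bibitem[Go]{Go} C.~S.~Gordon, Isospectral closed Riemannian manifolds which
are not locally isometric, J. Differential Geom. 37 (1993), 639--649.
\bibitem[GR]{GR} C.~S.~Gordon, J.~P.~Rossetti, Boundary volume and length
spectra of Riemannian manifolds: what the middle degree Hodge spectrum
doesn't reveal, Ann. Inst. Fourier 53 (2003), 2297--2314.
\bibitem[LM]{LM} B.~Linowitz, J.~S.~Meyer, On the isospectral
orbifold-manifold problem for nonpositively curved locally symmetric
spaces, arXiv:1504.01805.
\bibitem[N]{N} M.~V.~Nori, On subgroups of $GL_n(\F_p)$,
Invent. Math. 88 (1987), 257--275.
\bibitem[OAI]{OAI} OpenAI, Schanuel's conjecture, preprint with Lean
formalization, December 2026, \texttt{github.com/openai/math}.
\bibitem[P]{P} J.~Pila, O-minimality and the Andr\'e--Oort conjecture for
$\C^n$, Ann. of Math. 173 (2011), 1779--1840.
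\bibitem[PW]{PW} J.~Pila, A.~J.~Wilkie, The rational points of a definable
set, Duke Math. J. 133 (2006), 591--616.
\bibitem[PZ]{PZ} J.~Pila, U.~Zannier, Rational points in periodic analytic
sets and the Manin--Mumford conjecture,
Rend. Lincei Mat. Appl. 19 (2008), 149--162.
\bibitem[PR]{PR} G.~Prasad, A.~S.~Rapinchuk, Weakly commensurable arithmetic
groups and isospectral locally symmetric spaces,
Publ. Math. IH\'ES 109 (2009), 113--184.
\bibitem[PR2]{PR2} G.~Prasad, A.~S.~Rapinchuk, On the fields generated by
the lengths of closed geodesics in locally symmetric spaces,
arXiv:1110.0141.
\bibitem[PS]{PS} S.~Pujahari, P.~P.~Satpathy, Near isospectrality and
spectral rigidity for compact locally symmetric manifolds,
arXiv:2606.09320.
\bibitem[R]{R} M.~S.~Raghunathan, Discrete Subgroups of Lie Groups,
Springer, 1972.
\bibitem[V]{V} M.-F.~Vign\'eras, Vari\'et\'es riemanniennes isospectrales et
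non isom\'etriques, Ann. of Math. 112 (1980), 21--32.
\bibitem[W]{W} J.~Winkelmann, On elliptic curves in $SL_2(\C)/\Gamma$,
Schanuel's conjecture and geodesic lengths,
Nagoya Math. J. 176 (2004), 159--180.
\bibitem[Y]{Y} S.-K.~Yeung, Isospectral problem of locally symmetric spaces,
Int. Math. Res. Not. (2011).
\bibitem[Z]{Z} U.~Zannier, Hilbert irreducibility above algebraic groups,
Duke Math. J. 153 (2010), 397--425.
\end{thebibliography}
\end{document}
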